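\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,paralist}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\capp}{Cap}
\DeclareMathOperator{\Up}{Up}
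\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dv}{\mathbf{dim}}

\begin{document}
\title[Restricted Coxeter arrangements]{Restricted Coxeter arrangements, fusion unfolding and the $K(\pi,1)$ property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the restriction of a Coxeter arrangement to an intersection of its hyperplanes is a $K(\pi,1)$ arrangement. This holds for every Coxeter group of finite rank and every intersection meeting the open Tits cone.
The proof unfolds the Coxeter graph by means of fusion categories and studies reflection functors for the preprojective algebra of the unfolded graph.
The affine case covers the arrangements of Iyama--Wemyss, and we deduce that the Hirano--Wemyss space of normalised stability conditions of a $3$-fold flop is contractible.
\end{abstract}

\maketitle

\section*{Introduction}
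Our starting point is a classical theorem on real hyperplane arrangements.
\begin{theorem*}[Deligne \cite{Del}]
If the chambers of a finite central real arrangement are simplicial cones, then its complexified complement is aspherical.
\end{theorem*}
\noindent This applies to the arrangement of a finite Coxeter group. It also applies to the restriction of that arrangement to any intersection of its hyperplanes, since such a restriction is again simplicial.

For an infinite Coxeter group the arrangement lives in the Tits cone, and its asphericity is the $K(\pi,1)$ conjecture for Artin groups. After the work of Charney--Davis \cite{CD}, Paolini--Salvetti \cite{PS} and many others, a proof of the full conjecture was given in the recent preprint \cite{OA1}.
This leaves the restrictions open. They are usually not Coxeter arrangements, and asphericity does not pass to restrictions in general \cite{AMR}.
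They are the \emph{Tits cone intersections} of Iyama--Wemyss \cite{IW}, and in affine type they govern the derived categories of $3$-fold flops \cite{HW}.
To our knowledge, asphericity of the infinite ones was available only in low dimension, by methods going back to Falk \cite{Fa}, and for special families; see Goldman--Huang \cite{GH} for recent progress on affine arrangements.

Let $(W,S)$ be a Coxeter system and let $J\subseteq S$ generate a finite subgroup. We write $Y_J$ for the complexified complement of the arrangement induced on the fixed space of $W_J$ (Definition \ref{defn: restriction}). Up to the action of $W$, this accounts for every intersection of reflection hyperplanes that meets the open Tits cone.
\begin{thmx}[= Theorem \ref{thm: main}]\label{thmA}
For every Coxeter system $(W,S)$ of finite rank and every spherical subset $J\subseteq S$, the space $Y_J$ is aspherical.
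\end{thmx}

The proof attaches an object of a derived category to each chamber of the universal cover. It shows that a single object recognises the base chamber, which gives the following.
\begin{thmx}[= Theorem \ref{thm: faithful}]
The action of $\pi_1(Y_J)$ by reflection functors is faithful. In particular, the natural map from $\pi_1(Y_J)$ to the Artin group of $(W,S)$ is injective.
\end{thmx}

Hirano and Wemyss \cite{HW} showed that the distinguished component of normalised stability conditions of a $3$-fold flop is a regular covering of the complement of a restricted affine arrangement. Its contractibility requires both asphericity and faithfulness, and we obtain both.
\begin{thmx}[= Theorem \ref{thm: flops}]\label{thmC}
Let $\mathcal X\to\operatorname{Spec}R$ be a $3$-fold flopping contraction, where $R$ is complete local and $\mathcal X$ has at worst Gorenstein terminal singularities. Let $\sE$ be the derived category of coherent sheaves on $\mathcal X$ supported on the closed fibre. Then $\Stab^\circ_n\sE$ is contractible.
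\end{thmx}

We use two ideas from earlier work. The first is Heng's \cite{He}: the number $2\cos(\pi/m)$ is the dimension of an object in a fusion category, and this \emph{unfolds} any Coxeter graph to a classical graph whose reflection functors lift the reflections of $W$. Unfoldings of Coxeter graphs go back to \cite{Lu,Cr}, and the corresponding Artin group actions were constructed by Heng--Licata \cite{HL}.
The second comes from \cite{OA1,OA2}: count the composition factors of a framed object degree by degree, interpolate the counts harmonically on spherical subsets, and use the result as a height. We also borrow the word \emph{cap} from there, but we use no theorem of those papers.

The new part is the local analysis in Section \ref{sec: heights}. We retain only the top degree and express the height, on each apartment, as the support function of a Harder--Narasimhan polytope in the sense of \cite{BKT}. An averaging inequality then moves points from one apartment to the next \emph{without leaving the restricted arrangement}, although that arrangement has in general no reflection symmetry.

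\subsection*{Outline of the paper}
Section \ref{sec: prelim} replaces the universal cover of $Y_J$ by a poset. Section \ref{sec: unfolding} contains the unfolding and the required facts on reflection functors. Sections \ref{sec: heights} and \ref{sec: main} contain the proofs of the first two theorems. Section \ref{sec: flops} treats flops, and Section \ref{sec: remarks} collects some remarks.

\subsection*{Notation and Convention}
For $s\ne t$ in $S$ put $b_{st}=2\cos(\pi/m_{st})$, with $b_{st}=2$ if $m_{st}=\infty$. The space $V=\bbR^S$ has basis $(\alpha_s)$, and $W$ acts by
\[
s(d)=d-(Bd)_s\,\alpha_s,\qquad (Bd)_s:=2d_s-\sum_{t\ne s}b_{st}d_t .
\]
A subset $T\subseteq S$ is \emph{spherical} if $W_T$ is finite, or equivalently if the submatrix $B_T$ is positive definite. In that case $B_T^{-1}$ has non-negative entries and positive diagonal, and $w_T$ denotes the longest element. We write $V_T=\bbR^T$ and let $(\omega_t)$ be the dual basis of $V_T^*$. A functional $\theta\in V_T^*$ is \emph{dominant} if $\theta(\alpha_t)\ge0$ for all $t\in T$.

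Posets are identified with their order complexes, and the empty set is not contractible. Modules are left modules and complexes are graded cohomologically.

\section{Preliminaries: restricted arrangements and the Deligne poset}\label{sec: prelim}

\subsection{Restricted arrangements}
Fix a spherical subset $J$. Let $L=\{\theta\in V^*\mid\theta(\alpha_j)=0\text{ for }j\in J\}$, and let $U$ be the intersection of $L$ with the open Tits cone. This is a non-empty open convex cone in $L$.

\begin{definition}\label{defn: restriction}
The \emph{restricted arrangement} $\cA_J$ consists of the hyperplanes of $L$ that are cut out by reflection hyperplanes and meet $U$. Its \emph{complexified complement} is
\[
Y_J:=(U+iL)\setminus\bigcup_{H\in\cA_J}(H+iH).
\]
\end{definition}

The facets of $\cA_J$ in $U$ are the facets of the Coxeter complex that lie in $U$. Each therefore has a \emph{type}, which is a spherical subset of $S$. We write $J(C)$ for the type of a chamber $C$ of $\cA_J$. The facets in the closure of $C$ correspond to the spherical subsets containing $J(C)$, and the wall of type $J(C)\cup\{s\}$ is called the \emph{wall $s$} of $C$. The base chamber $C_0$ is the face of type $J$ of the fundamental chamber.

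Let $w_C\in W$ be the unique Coxeter chamber that has $C$ as a face and lies on the positive side of $\alpha_j$ for all $j\in J$. Put $x(C,C')=w_C^{-1}w_{C'}$. Its length is the number of reflection hyperplanes separating $C$ from $C'$, so these lengths add along minimal galleries of $\cA_J$.

Suppose $C'$ is opposite to $C$ across a facet of type $T$. We call a minimal gallery from $C$ to $C'$ a \emph{half-turn}; a wall-crossing is a special case. The inversions of $x=x(C,C')$ are the positive roots of $T$ that are not roots of $J(C)$. Hence
\begin{equation}\label{eq: ribbon}
w_T=x^{-1}w_{J(C)}=w_{J(C')}\,x^{-1},
\end{equation}
with lengths adding in both products (compare \cite{BH}).

\subsection{The Deligne poset}
For a facet $F$, let $Y_F\subseteq Y_J$ be the open set of points whose real part lies in the open star of $F$. The hyperplanes containing $F$ form a finite arrangement $\cA_F$ in $L$, which is simplicial after dividing by the span of $F$.

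\begin{definition}
The \emph{Deligne poset} $\cD$ is the set of connected components of the preimages of the sets $Y_F$ in the universal cover $\widetilde Y_J$, ordered by inclusion.
\end{definition}

\begin{proposition}\label{prop: nerve}
The spaces $\widetilde Y_J$ and $\cD$ are homotopy equivalent.
\end{proposition}
\begin{proof}
Shrinking towards a point of $F$ shows that the inclusion of $Y_F$ in the complexified complement of $\cA_F$ is a homotopy equivalence. This inclusion factors through $Y_J$. So $Y_F$ is $\pi_1$-injective in $Y_J$, and it is aspherical by Deligne's theorem. Every element of $\cD$ is therefore a contractible open set.

Send a point of $\widetilde Y_J$ to the smallest element of $\cD$ containing it. The preimage of $\cD_{\le c}$ is the open set $c$ itself. McCord's theorem \cite{Mc}, that a map is a weak equivalence if it is one over each member of a basis of open sets, now applies.
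\end{proof}

An element $c\in\cD$ has the type $T(c)$ of its facet. The elements above $c$ correspond to the spherical subsets containing $T(c)$. A \emph{ray} of $c$ is an element $r<c$ with $|T(r)|=|T(c)|-1$. The minimal elements of $\cD$ are called \emph{chambers}. We write $J(z)$ for the type of a chamber $z$, and $\Ch(c)$ for the set of chambers below $c$. Fix a chamber $z_0$ over $C_0$.

We use two standard facts.
\begin{enumerate}[(D1)]
\item The fundamental groupoid of $Y_J$, based at the chambers, is generated by positive wall-crossings. The relations identify positive minimal galleries with the same ends \cite{Sa,Pa}. Thus a chamber of $\cD$ is a class of galleries starting at $C_0$. We write $z\to z'$ for a positive wall-crossing.
\item Order $\Ch(c)$ by setting $z\preceq z'$ if a positive gallery in $\Ch(c)$ leads from $z$ to $z'$. Intervals are finite, and any two chambers have common upper and lower bounds. If $z_1\to z\leftarrow z_2$ cross different walls of $z$, then $z_1$ and $z_2$ have a greatest lower bound. It is the start of the positive half-turn that ends at $z$ and turns about the intersection of the two walls \cite[\S1]{Del}.
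\end{enumerate}

\section{Unfolding and reflection functors}\label{sec: unfolding}

\subsection{The framed unfolding}
Following \cite{He}, let $\cC$ be the Deligne tensor product of the Temperley--Lieb--Jones categories attached to the finite labels of the Coxeter graph, where only the even part is used for odd labels. For $s\ne t$ it contains a self-dual object $E_{st}=E_{ts}$ with $\FP(E_{st})=b_{st}$. For a finite label $m\geq 3$ this is the Jones--Wenzl object with index $m-3$. For the labels $2$ and $\infty$ we take $0$ and $\mathbf 1\oplus\mathbf 1$.

\begin{definition}
The \emph{framed unfolding} $\check\Gamma$ is the following graph. It has a vertex $(A,s)$ of \emph{colour} $s$ for each $A\in\Irr(\cC)$ and $s\in S$. For $s\neq t$ there are $\dim\Hom(E_{st}\otimes A,A')$ edges between $(A,s)$ and $(A',t)$. There is one further vertex $f$, of colour $f$, joined to every other vertex by two edges.
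\end{definition}

\begin{example}
The linear graph with labels $5,3,3,3$ defines a cocompact reflection group in hyperbolic $4$-space. Here $\cC$ is the Fibonacci category. Apart from $f$, the unfolding is the tree with three arms of lengths $1,3,5$.
\end{example}

Put $\hat S=S\sqcup\{f\}$ and $b_{sf}=2\sum_A\FP(A)$. The formulas for $(Bd)_s$ and $s(d)$ then make sense for $d\in\bbR^{\hat S}$ and $s\in S$. For a vector $n$ on the vertices of $\check\Gamma$ define
\[
\varphi(n)_s=\sum_A\FP(A)\,n_{(A,s)},\qquad\varphi(n)_f=n_f .
\]
Let $\check s$ be the product of the commuting simple reflections of colour $s$. Since $\FP$ is a ring homomorphism on the fusion ring, $\varphi\circ\check s=s\circ\varphi$.

\begin{lemma}\label{lem: lift}
The assignment $s\mapsto\check s$ defines a homomorphism $w\mapsto\check w$ that lifts reduced words to reduced words. If $T$ is spherical, then $\check w_T$ is the longest element on the vertices with colour in $T$.
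\end{lemma}
\begin{proof}
Let $\check w$ be the lift of any word for $w$. Then $\varphi(\check w\alpha_{(A,s)})=\FP(A)\,w\alpha_s$, so the roots $\check w\alpha_{(A,s)}$ and $w\alpha_s$ have the same sign. Signs of roots detect descents, and all three assertions follow.
\end{proof}

\subsection{Reflection functors}
Let $\Pi$ be the completed preprojective algebra of $\check\Gamma$ over $\bbC$, with idempotents $e_v$ and simple modules $S_v$. Let $\sD$ be the derived category of complexes with finite-dimensional total cohomology. For a finite-dimensional module $H$, let $\dv H\in\bbR^{\hat S}$ be the image of its dimension vector under $\varphi$. We say that $H$ is \emph{supported on $T$} if $\dv H\in V_T$.

The graph $\check\Gamma$ is connected and not Dynkin, so the results of \cite{IR} and \cite[\S III.1]{BIRS} apply. Put $I_v=\Pi(1-e_v)\Pi$. The product of the ideals $I_v$ along a reduced word depends only on the group element, and it agrees with their derived tensor product. It is a tilting module of projective dimension at most one on each side, with endomorphism ring $\Pi$.

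By Lemma \ref{lem: lift} we obtain, for each $w\in W$, an ideal $I_w$ and an autoequivalence $R_w=I_w\Lotimes_\Pi-$. These have the following properties.
\begin{enumerate}[(R1)]
\item $R_xR_y\cong R_{xy}$ if $\ell(xy)=\ell(x)+\ell(y)$. On the alternating sum of the vectors $\dv H^k$, the functor $R_w$ acts as $w$.
\item Applied to a module, $R_w$ has cohomology in degrees $-1,0$, and $R_w^{-1}$ has cohomology in degrees $0,1$. In particular $R_w$ preserves $\sD^{\le k}$, and $H^k(R_wX)=I_w\otimes H^k(X)$ for $X\in\sD^{\le k}$.
\item If $w\in W_T$ and $t\notin T$, then $R_w^{\pm1}$ does not change the $t$-coordinate of any $\dv H^k$.
\end{enumerate}
The last property holds because the cone of $I_v\Lotimes X\to X$ has only $S_v$ as a composition factor.

The next lemma is a form of a criterion of Brav--Thomas \cite{BT}.
\begin{lemma}\label{lem: garside}
Let $T$ be spherical.
\begin{enumerate}[(i)]
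\item There is an involution $v\mapsto v^*$ of the vertices with colour in $T$ such that $R_{w_T}S_v\cong S_{v^*}[1]$.
\item An object $X$ lies in $R_{w_T}\sD^{\le k}$ if and only if $X\in\sD^{\le k}$ and $H^k(X)$ has no simple quotient with colour in $T$.
\item If $X\in\sD^{\le k}$ and $H^k(X)$ is supported on $T$, then $R_{w_T}X\in\sD^{\le k-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $I_v\otimes S_v=0$, and $\check w_T$ has a reduced word ending in $v$. So $R_{w_T}S_v$ is a module placed in degree $-1$. Its class is $\check w_T\alpha_v=-\alpha_{v^*}$.

(ii) Write $X=R_{w_T}X'$. By (i),
\[
\Hom(X,S_{v^*}[1-l])=\Hom(X',S_v[-l])\quad\text{for all } l.
\]
If $X'\in\sD^{\le k}$, then $X\in\sD^{\le k}$, and taking $l=k+1$ shows that $H^k(X)$ has no such quotient. Conversely, suppose $X\in\sD^{\le k}$ and $X'$ has top degree $l>k$. By (R3), $H^l(X')$ is supported on $T$, so the right side is non-zero for some $v$. This forces $l=k+1$ and gives a quotient $S_{v^*}$ of $H^k(X)$.

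(iii) The module $H^k(R_{w_T}X)$ is supported on $T$, and by (ii) it has no simple quotient.
\end{proof}

\subsection{Support functions}
Let $T$ be spherical. For $d\in\bbR^{\hat S}$ there is a unique vector $p$ that agrees with $d$ outside $T$ and satisfies $(Bp)_t=0$ for $t\in T$. We call it the \emph{$T$-harmonic extension} of $d$. It is fixed by $W_T$, and it is non-negative if $d$ is.

Given a module $H$, let $p$ be the $T$-harmonic extension of $\dv H$. For $\theta\in V_T^*$ define
\[
\mu_H(\theta):=\max_N\ \theta\bigl(\dv(H/N)-p\bigr),
\]
where $N$ ranges over the submodules of $H$ supported on $T$. This function is convex and positively homogeneous. Part (i) below is a version of results in \cite{BKT}.

\begin{lemma}\label{lem: support}
\begin{enumerate}[(i)]
\item If $w\in W_T$ and $\theta$ is dominant, then $\mu_H(w\theta)=\theta\bigl(\dv(I_{w^{-1}}\otimes H)-p\bigr)$.
\item Let $T'\subseteq T$. Suppose that $H$ has no simple quotient with colour in $T'$, and that $\theta(\alpha_s)\le0$ for all $s\in T'$. Then $\mu_H(w\theta)\le\mu_H(\theta)$ for all $w\in W_{T'}$.
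\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $R=R_{w^{-1}}$. For every $N$, right exactness and (R1) give the coordinatewise inequalities
\[
\dv H^0(RH)\ \ge\ \dv H^0(R(H/N))\ \ge\ w^{-1}\dv(H/N).
\]
It remains to find an $N$ giving equality. Apply $R^{-1}$ to the triangle $H^{-1}(RH)[1]\to RH\to H^0(RH)$. By (R2) and the long exact sequence, both outer terms become modules. We obtain a submodule $N\subseteq H$ with $R(H/N)\cong H^0(RH)$, and it is supported on $T$ by (R3).

(ii) We first show that $\mu_H(s\theta)\le\mu_H(\theta)$ whenever $s\in T'$ and $\theta(\alpha_s)\le0$. Let $Q=H/N$ attain the maximum for $s\theta$. At a vertex $v$ of colour $s$, the preprojective relation gives a complex
\[
e_vQ\longrightarrow\bigoplus_{v'\text{---}v}e_{v'}Q\longrightarrow e_vQ ,
\]
with the sum taken over the edges at $v$. The second map is onto, since $Q$ has no quotient $S_v$. The kernel of the first map is the $S_v$-socle of $Q$. Hence
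\[
2\dim e_vQ-\sum_{v'\text{---}v}\dim e_{v'}Q\le\dim\Hom(S_v,Q).
\]
Let $Q'$ be the sum of these socles, and write $\dv Q'=a\alpha_s$. Summing with Frobenius--Perron weights gives $(B\dv Q)_s\le a$. Since $\theta(\alpha_s)\le0$,
\[
\mu_H(s\theta)=\theta(\dv Q-p)-(B\dv Q)_s\,\theta(\alpha_s)\le\theta(\dv(Q/Q')-p)\le\mu_H(\theta).
\]

For general $w$, apply this along a reduced word $w=s_l\cdots s_1$. The sign condition holds at each step because $s_1\cdots s_{i-1}\alpha_{s_i}$ is a positive root of $T'$.
\end{proof}

\section{Heights and caps}\label{sec: heights}

\subsection{Heights}
Put $X_{z_0}=S_f$. For a crossing $z\to z'$ lying over $C,C'$, put $X_{z'}=R_{x^{-1}}X_z$ with $x=x(C,C')$. By (D1) and (R1), this defines $X_z\in\sD$ up to isomorphism for every chamber $z$ of $\cD$.

Let $c\in\cD$ have type $T$. For $t\in\hat S\setminus T$, the number
\[
d^k_t(c):=(\dv H^k(X_z))_t
\]
is independent of $z\in\Ch(c)$, by (R3). Note that $d_f^0(c)=1$.

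\begin{definition}
Let $k(c)\ge0$ be the largest $k$ for which some $d_t^k(c)$ is non-zero. Let $p(c)$ be the $T$-harmonic extension of $(d_t^{k(c)}(c))_{t\notin T}$, and let $h(c)$ be the sum of its coordinates. The \emph{height} of $c$ is the pair $\hgt(c)=(k(c),h(c))$, and heights are ordered lexicographically. We set
\[
\capp(c)=\{c'<c\mid\hgt(c')<\hgt(c)\},\qquad\Up(c)=\{c'>c\mid\hgt(c')\le\hgt(c)\}.
\]
\end{definition}
The values of $h$ lie in a finitely generated submonoid of $\bbR_{\ge0}$, so the set of heights is well ordered.

We record how the height changes between comparable elements. Put $k=k(c)$ and $p=p(c)$. If $c'<c$ has type $T'$, then $k(c')\ge k$. When $k(c')=k$, linearity of harmonic extension gives
\begin{equation}\label{eq: down}
h(c')-h(c)=\sum_{t\in T\setminus T'}a_t\,\bigl(d^k_t(c')-p_t\bigr)\qquad\text{for some }a_t>0.
\end{equation}

Now let $c'>c$ have type $T'$, and put $y_s=(Bp)_s$. The $T'$-harmonic extension of $p$ is $p-B_{T'}^{-1}(y|_{T'})$. It equals $p(c')$ if $k(c')=k$, and it is zero if $k(c')<k$. Hence $\hgt(c')$ is less than, equal to or greater than $\hgt(c)$ according as
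\begin{equation}\label{eq: up}
\sum_{s\in T'\setminus T}\lambda_s\,y_s
\end{equation}
is positive, zero or negative. Here $\lambda_s>0$ are the column sums of $B_{T'}^{-1}$.

\begin{lemma}\label{lem: up}
\begin{enumerate}[(i)]
\item There is an element above $c$ of smaller height if and only if some $y_s$ is positive. In that case $\Up(c)$ is contractible.
\item If $c\in\capp(\hat c)$, then $\Up(c)\cap\cD_{<\hat c}$ is empty or contractible.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify the elements above $c$ with their types. By \eqref{eq: up}, the map $T'\mapsto\{s\in T'\mid y_s\ge0\}$ is a decreasing retraction of $\Up(c)$. Its image consists of the spherical $T'\supsetneq T$ on which $y\ge0$.

(i) Necessity follows from \eqref{eq: up}. Suppose $y_{s_0}>0$, and let $T'\supseteq T$ be spherical with $y\ge0$ on $T'$. We claim that $T'\cup\{s_0\}$ is spherical.

Let $G$ be the connected component of $s_0$ in $T'\cup\{s_0\}$. Since $p\ge0$, the vector $B_G(p|_G)\ge y|_G$ is non-negative and non-zero. Pairing it with the Perron--Frobenius eigenvector of $B_G$ shows that the least eigenvalue of $B_G$ is positive. This proves the claim. So $T\cup\{s_0\}$ is an element of smaller height, and $T'\subseteq T'\cup\{s_0\}\supseteq T\cup\{s_0\}$ contracts the image of the retraction.

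(ii) Let $E=\{s\in T(\hat c)\mid y_s\ge0\}$. Then $E\ne T(\hat c)$, because $\hgt(\hat c)>\hgt(c)$. Our poset retracts onto $\{T'\mid T\subsetneq T'\subseteq E\}$, which is empty or has a greatest element.
\end{proof}

\subsection{Apartments}
Fix $c$ of type $T$, and keep $k=k(c)$ and $p=p(c)$. For $z\in\Ch(c)$ and $n\ge0$ put $X^n_z=R_{w_{J(z)}}^nX_z$. This modification does not change the counts $d^l_t(z)$. If $z'$ is obtained from $z$ by a positive half-turn about a facet of type $T'$, with Coxeter group element $x$, then \eqref{eq: ribbon} gives
\begin{equation}\label{eq: halfturn}
X^n_{z'}\cong R_{x^{-1}}X^n_z,\qquad X^{n+1}_{z'}\cong R_{w_{T'}}X^n_z .
\end{equation}
Define
\[
K_n=\{z\in\Ch(c)\mid X_z^n\in\sD^{\le k}\},\qquad H_z=H^k(X_z^{n+1})\quad\text{for }z\in K_n .
\]
By (R2), $K_n$ is upward closed for $\preceq$, and $K_n\subseteq K_{n+1}$.

\begin{lemma}\label{lem: K}
\begin{enumerate}[(i)]
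\item Let $z\in K_n$. Let $z'$ be the start of the positive half-turn that ends at $z$ and turns about a facet of type $T'\subseteq T$. Then $z'\in K_n$ if and only if $H_z$ has no simple quotient with colour in $T'$.
\item Any two chambers of $K_n$ have a common lower bound in $K_n$.
\item If $c'<c$ and $k(c')=k$, then $\Ch(c')$ meets $K_n$ for all large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) This follows from \eqref{eq: halfturn} and Lemma \ref{lem: garside}(ii).

(ii) Choose a lower bound $m$ and an upper bound $m'$ for the two chambers in $\Ch(c)$. Consider the finite set $K_n\cap[m,m']$. Suppose $z_1\to z\leftarrow z_2$ lie in it and cross the walls $s\ne t$ of $z$. By (i), $H_z$ has no simple quotient with colour in $J(z)\cup\{s\}$ or in $J(z)\cup\{t\}$. By (i) again and (D2), the greatest lower bound of $z_1$ and $z_2$ lies in our set.

Newman's diamond lemma shows that all maximal descending chains from $m'$ in this set end at the same chamber. That chamber is the required lower bound.

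(iii) Start at any $z\in\Ch(c')$, and let $z_n$ be the result of $n$ positive half-turns about the facet of $c'$. Then $X^n_{z_n}\cong R^n_{w_{T(c')}}X_z$. The cohomology of $X_z$ in degrees above $k$ is supported on $T(c')$. So Lemma \ref{lem: garside}(iii) gives $z_n\in K_n$ for large $n$.
\end{proof}

Let $z\in K_n$ lie over $C$, and let $F$ be the facet of $c$. Transporting by $w_C^{-1}$ and dividing by the span of $F$ identifies $\cA_F$ with a simplicial fan in
\[
L_z=\{\theta\in V_T^*\mid\theta(\alpha_j)=0\text{ for }j\in J(z)\}.
\]
A chamber $C'$ of $\cA_F$ corresponds to the cone spanned by the $x\omega_t$, where $x=x(C,C')$ and $t\in T\setminus J(C')$. Attach to this cone the end $z'$ of the positive minimal gallery from $z$ to $C'$. Attach to its non-zero faces the corresponding elements between $z'$ and $c$.

This is well defined. Indeed, minimal galleries to the chambers around a given face can all be routed through the chamber of its star nearest to $C$. We call the resulting family of elements of $\cD_{<c}$ the \emph{apartment} of $z$. All its elements $c'$ have $k(c')=k$.

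Let $\mu_z$ be the restriction of $\mu_{H_z}$ to $L_z$. Since $H_{z'}=I_{x^{-1}}\otimes H_z$, Lemma \ref{lem: support}(i) shows that the convex function $\mu_z$ is linear on each cone of the fan, with
\begin{equation}\label{eq: mu}
\mu_z(x\omega_t)=d^k_t(z')-p_t .
\end{equation}
By \eqref{eq: down}, a ray of the apartment lies in $\capp(c)$ exactly when $\mu_z$ is negative on it.

The next lemma is the key step.
\begin{lemma}\label{lem: fold}
Let $z^-\to z$ be a crossing in $K_n$ through the wall $s$ of $z$. Put $L_z^+=\{\theta\in L_z\mid\theta(\alpha_s)\ge0\}$ and $T'=J(z)\cup\{s\}$.
\begin{enumerate}[(i)]
\item The elements attached to the cones in $L^+_z$ also belong to the apartment of $z^-$.
\item Let $\theta\in L_z\setminus L_z^+$, and let $\bar\theta$ be the average of its $W_{T'}$-orbit. For all small $\varepsilon\ge0$, the point $\theta_\varepsilon=\bar\theta+\varepsilon(\bar\theta-\theta)$ lies in $L_z^+$ and satisfies $\mu_z(\theta_\varepsilon)\le\mu_z(\theta)$.
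\end{enumerate}
\end{lemma}
\begin{proof}
(i) A minimal gallery from $z^-$ to a chamber across the wall can be chosen to pass through $z$.

(ii) By Lemma \ref{lem: K}(i), $H_z$ has no simple quotient with colour in $T'$. Also $\theta(\alpha_t)\le0$ for all $t\in T'$. So Lemma \ref{lem: support}(ii) gives $\mu_{H_z}\le\mu_z(\theta)$ on the orbit $W_{T'}\theta$, and hence on its convex hull. The average $\bar\theta$ lies in the relative interior of this hull, so the hull contains $\theta_\varepsilon$ for small $\varepsilon$.

Finally $\bar\theta$ vanishes on $\alpha_t$ for all $t\in T'$. Thus $\theta_\varepsilon\in L_z$ and $\theta_\varepsilon(\alpha_s)=-\varepsilon\theta(\alpha_s)\ge0$.
\end{proof}

\subsection{Caps}
We use the following form of combinatorial Morse theory \cite{BB}. Let $\mathcal Q_0$ be a subset of a poset $\mathcal Q$, and well-order its complement. The \emph{descending link} of $q\notin\mathcal Q_0$ consists of the elements comparable with $q$ that lie in $\mathcal Q_0$ or precede $q$. Adding the elements in order attaches a cone over each descending link. Therefore:
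\begin{itemize}
\item if all descending links are contractible, then $\mathcal Q_0\subseteq\mathcal Q$ is a homotopy equivalence;
\item if $\mathcal Q_0=\emptyset$ and each descending link is empty or contractible, then each component of $\mathcal Q$ is contractible.
\end{itemize}
We always order by height, then by \emph{decreasing} size of type, and then by an arbitrary well-order.

\begin{proposition}\label{prop: cap}
For every $c\in\cD$, the poset $\capp(c)$ is empty or contractible.
\end{proposition}
\begin{proof}
We first show that a non-empty cap is connected. Call a ray of $c$ \emph{negative} if it lies in $\capp(c)$. By \eqref{eq: down}, each element of the cap lies below a negative ray. Moreover, two negative rays above a common chamber are both above an element of the cap.

The set $\{\mu_z<0\}$ is convex, and each cone meeting it has a negative ray. Following a straight segment, we see that all negative rays of one apartment lie in one component of the cap.

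Let $r,r'$ be any two negative rays. By Lemma \ref{lem: K}, for large $n$ there are chambers $z\le r$ and $z'\le r'$ in $K_n$, and they have a common lower bound $z''\in K_n$. Descend from $z$ to $z''$ one wall at a time. By Lemma \ref{lem: fold}, if an apartment has a negative point, then it has one in the half-space shared with the next apartment. The two apartments then share a negative ray. Thus $r$ is connected to the negative rays of the apartment of $z''$, and so is $r'$.

Now use induction on $|T(c)|$, and apply Morse theory to $\capp(c)$ with $\mathcal Q_0=\emptyset$. The descending link of $c'$ is the join of $\capp(c')$ and $\Up(c')\cap\cD_{<c}$. Each factor is empty or contractible, by induction and by Lemma \ref{lem: up}(ii). So the connected poset $\capp(c)$ is contractible.
\end{proof}

Comparable elements may have equal heights. The next proposition controls this.

\begin{proposition}\label{prop: ties}
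Let $c'<c$ with $k(c')=k(c)$ and $p(c')=p(c)$. Then $\capp(c')$ is empty if and only if $\capp(c)$ is empty.
\end{proposition}
\begin{proof}
Since $\capp(c')\subseteq\capp(c)$, only one direction needs proof. We use induction on $|T(c)|$.

Call a non-zero cone of an apartment \emph{null} if $\mu_z$ vanishes on it. Equivalently, its element has the same $k$ and $p$ as $c$. Call it \emph{good} if it is null and its element has empty cap. If one null cone is a face of another, then by induction either both are good or neither is.

\smallskip\noindent\emph{Step 1: if the apartment of $z$ has a good cone, then $\mu_z\ge0$.}
Let $\sigma$ be the good cone. Applying \eqref{eq: down} to the rays of its element, and using \eqref{eq: mu}, we see that $\mu_z\ge0$ on every ray of every cone containing $\sigma$. So a relative interior point of $\sigma$ is a local minimum of the convex function $\mu_z$, with value $0$.

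\smallskip\noindent\emph{Step 2: if moreover $z^-\to z$ is a crossing in $K_n$, then the apartment of $z^-$ has a good cone.}
We use the notation of Lemma \ref{lem: fold}, and look for a good cone in $L_z^+$. By Step 1, $Z=\{\mu_z=0\}$ is a convex cone and a union of cones of the fan. By Lemma \ref{lem: fold}(ii), it contains a non-zero point of $L_z^+$. If $Z$ is not a line, then $Z\setminus\{0\}$ is connected. All non-zero cones in $Z$ are then good, and we are done.

So let $Z=\bbR\theta$, where the good ray is spanned by $\theta$, and assume $\theta(\alpha_s)<0$. The average $\bar\theta$ lies in $Z$ and on the wall $s$, so $\bar\theta=0$. Hence there is $\gamma\in V_{T'}$ with $\theta(\alpha_t)=(B\gamma)_t$ for all $t\in T$. Let $G$ be the connected component of $s$ in $T'$. Since $B\gamma$ vanishes on $J(z)$ and is negative at $s$, the vector $\gamma$ is negative on $G$ and zero elsewhere.

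We claim that $G$ is a connected component of $T$. Suppose instead that $t\in T\setminus G$ is adjacent to $G$. Then $t\notin T'$ and $\theta(\alpha_t)>0$. From $\mu_z(\theta)=\mu_z(-\theta)=0$ we get $\theta(\dv N)=0$ for every submodule $N\subseteq H_z$ supported on $T$. Considering composition series, no such $N$ has a factor of colour $t$. Therefore
\[
\mu_z(\pm\omega_t)=\pm(\dv H_z-p)_t .
\]
Both values are non-negative, so $\omega_t\in Z$. This is impossible, because $\omega_t$ lies on the wall $s$. The claim follows.

Thus $-\theta$ spans the ray $\omega_s$ of $z$, and $\theta$ spans the opposite ray of the chamber $z^+$ across the wall $s$. The chambers below these two rays are reached from $z$ and from $z^+$ by corresponding galleries, whose functors involve only colours in $T\setminus G$. These functors commute with the functor for $z\to z^+$, and the latter does not change the counts outside $G$. So the two rays have isomorphic caps. Hence $-\theta\in L_z^+$ also spans a good cone.

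\smallskip\noindent\emph{Step 3.}
Suppose that $\capp(c')$ is empty and that $c$ has a negative ray $r$. For large $n$, choose $z\le c'$ and $z'\le r$ in $K_n$, with a common lower bound $z''\in K_n$. The apartment of $z$ has a good cone, namely that of $c'$. Steps 1 and 2 give $\mu_{z''}\ge0$. But descending from $z'$ as in the proof of Proposition \ref{prop: cap} gives a point at which $\mu_{z''}<0$. This is a contradiction.
\end{proof}

\section{Asphericity and faithfulness}\label{sec: main}
Let $\Min\subseteq\cD$ be the set of elements that are comparable with no element of smaller height. By Lemma \ref{lem: up}(i), $c\in\Min$ if and only if $\capp(c)=\emptyset$ and $(Bp(c))_s\le0$ for all $s\in S$.

\begin{lemma}\label{lem: min}
If $c'<c$ have equal heights, then $c'\in\Min$ if and only if $c\in\Min$.
\end{lemma}
\begin{proof}
Suppose $c'\in\Min$. The sum \eqref{eq: up}, computed at $c'$, vanishes and has no positive term. So all its terms vanish and $p(c)=p(c')$.

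Suppose instead $c\in\Min$. No ray of $c$ is negative, so the vanishing sum \eqref{eq: down} has no negative term. Again $p(c)=p(c')$.

In both cases Proposition \ref{prop: ties} finishes the proof.
\end{proof}

\begin{theorem}\label{thm: main}
The space $Y_J$ is aspherical.
\end{theorem}
\begin{proof}
Apply Morse theory to $\cD$ with $\mathcal Q_0=\Min$. Let $c\notin\Min$. An element of $\Min$ comparable with $c$ has smaller height, by Lemma \ref{lem: min}. So the descending link of $c$ is the join of $\capp(c)$ and $\Up(c)$.

If $\capp(c)$ is non-empty, it is contractible by Proposition \ref{prop: cap}. Otherwise some $(Bp(c))_s$ is positive, and $\Up(c)$ is contractible by Lemma \ref{lem: up}(i). In either case the join is contractible. Hence $\Min$ is homotopy equivalent to $\cD$. In particular $\Min$ is connected.

Now consider $z_0$. We have $k(z_0)=0$, and $p(z_0)$ is the $J$-harmonic extension of the basis vector at $f$. So $(Bp(z_0))_s\le-b_{sf}<0$ for every $s\in S\setminus J$. By \eqref{eq: up}, every element above $z_0$ has greater height, and there is no element below $z_0$. Thus $z_0$ is an isolated point of $\Min$.

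Connectedness gives $\Min=\{z_0\}$. So $\cD$ is contractible, and so is $\widetilde Y_J$ by Proposition \ref{prop: nerve}.
\end{proof}

Sending a crossing to the positive lift of $x(C,C')$ defines a homomorphism from $\pi_1(Y_J)$ to the Artin group, by (D1). The action on $\sD$ factors through this homomorphism, by (R1).

\begin{theorem}\label{thm: faithful}
Let $z$ be a chamber of $\cD$ with $d^k_t(z)=0$ for all $k$ and all $t\in S\setminus J(z)$. Then $z=z_0$. Consequently $\pi_1(Y_J)$ acts faithfully on $\sD$ and embeds in the Artin group.
\end{theorem}
\begin{proof}
The computation just made for $z_0$ shows that $z\in\Min=\{z_0\}$. A loop that acts trivially fixes $S_f$, so its lift ends at such a chamber.
\end{proof}

\section{Stability conditions on flops}\label{sec: flops}

\subsection{The results of Iyama--Wemyss and Hirano--Wemyss}
Let $\mathcal X\to\operatorname{Spec}R$ and $\sE$ be as in Theorem \ref{thmC}. We quote the following from \cite{IW,HW}.

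There are an affine ADE diagram with vertex set $S$, a proper subset $J\subset S$, and a module-finite $R$-algebra $\Lambda$ such that $\sE$ is the derived category of $\Lambda$-modules with finite length cohomology. Let $\Pi_0$ be the completed preprojective algebra of the diagram, let $e=\sum_{t\in S\setminus J}e_t$, and let $\delta$ be the minimal imaginary root.
\begin{enumerate}[(F1)]
\item There is an element $g$ of the maximal ideal of $R$, regular on $\Lambda$, with $\Lambda/g\Lambda\cong e\Pi_0e$.
\item A gallery $\gamma$ of $\cA_J$ starting at $C_0$ determines a tilting complex $M_\gamma$, obtained from $\Lambda$ by iterated mutation. The indecomposable summands are indexed by the extremal rays of the current chamber. Crossing a wall mutates the summand whose ray is not on that wall, to the left or right according to the sign of the crossing. Closed galleries act on $\sE$ by $\mathbf R\!\Hom(M_\gamma,-)$, and this defines a homomorphism $\pi_1(Y_J)\to\operatorname{Auteq}\sE$.
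\item The component $\Stab^\circ_n\sE$ of normalised stability conditions is the regular covering of $\{Z\in Y_J\mid Z(\delta)=1\}$ associated with the kernel of this homomorphism.
\end{enumerate}
Here $U=\{\theta\in L\mid\theta(\delta)>0\}$. Dividing by $Z(\delta)$ shows that $Y_J$ is the product of the slice in (F3) with a half-plane.

\subsection{Contractibility}
In this case $\cC$ is the category of vector spaces, and $\Pi_0=\Pi/\Pi e_f\Pi$. For a chamber $z$, let $R_z$ be the composite of reflection functors along a gallery from $z_0$ to $z$. It also acts on perfect complexes. For $t\in S\setminus J(z)$ put $P_{z,t}=R_z^{-1}(\Pi e_t)$, so that
\[
d^k_t(z)=\dim\Hom(P_{z,t},S_f[k]).
\]
Define $P^0_{z,t}$ in the same way over $\Pi_0$, where the results of Section \ref{sec: unfolding} also hold, and put $P_z^0=\bigoplus_tP^0_{z,t}$.

\begin{lemma}\label{lem: unframed}
If $P^0_z$ is a projective module, then $z=z_0$.
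\end{lemma}
\begin{proof}
For $v\ne f$, the standard projective resolution of $S_v$ over $\Pi$ reduces to the one over $\Pi_0$. So $\Pi_0\Lotimes_\Pi I_v$ is the corresponding ideal of $\Pi_0$, and therefore $\Pi_0\Lotimes_\Pi P_{z,t}\cong P^0_{z,t}$. It follows that all indecomposable terms of the minimal complex of $P_{z,t}$ equal $\Pi e_f$, apart from one term in degree $0$.

Since $R_z$ fixes $\Pi e_f$, there are no morphisms of positive degree between $\Pi e_f$ and $P_{z,t}$ in either direction. By minimality, a highest term in positive degree would give such a morphism, and so would a lowest term in negative degree. Hence $P_{z,t}$ is concentrated in degree $0$. Being indecomposable, it has no summand $\Pi e_f$. So all $d_t^k(z)$ vanish, and Theorem \ref{thm: faithful} applies.
\end{proof}

\begin{lemma}\label{lem: mutation}
If $z\to z'$ crosses the wall $s$ of $z$, then $P^0_z$ is the left mutation of $P^0_{z'}$ at the summand whose ray is not on the wall.
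\end{lemma}
\begin{proof}
We work over $\Pi_0$. Let $x$ be the element of the crossing, and put $T'=J(z)\cup\{s\}$ and $I=I_{x^{-1}}$. Apply $R_{z'}$. The two objects then have the common summands $\Pi_0e_t$ for $t\notin T'$. Their remaining summands are $Ie_s$ and $\Pi_0e_{s^*}$, where $*$ is the involution of $T'$ from Lemma \ref{lem: garside}(i).

The multiplicity of $\Pi_0e_v$ in degree $-i$ of the minimal resolution of $Ie_s$ equals the multiplicity of $S_s$ in $H^i(R_{x^{-1}}^{-1}S_v)$. For $v\in T'$, equation \eqref{eq: ribbon} and Lemma \ref{lem: garside}(i) give
\[
R_{x^{-1}}^{-1}S_v\cong R_{w_{J(z)}}S_{v^*}[-1].
\]
So among these vertices only $s^*$ occurs, once, in degree $-1$.

For $t\notin T'$ we have $\operatorname{Ext}^1(Ie_s,\Pi_0e_t)=0$, so $\Pi_0e_t$ does not occur in degree $-1$. The resolution is therefore
\[
0\to\Pi_0e_{s^*}\to P\to Ie_s\to0,
\]
with $P$ a sum of common summands. The same vanishing says that the first map is a left approximation by the common summands. It is minimal because $Ie_s$ is indecomposable.
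\end{proof}

\begin{theorem}\label{thm: flops}
The homomorphism $\pi_1(Y_J)\to\operatorname{Auteq}\sE$ is injective, and $\Stab^\circ_n\sE$ is contractible.
\end{theorem}
\begin{proof}
Let $\gamma$ be a closed gallery that acts trivially. Then $M_\gamma$ and $\Lambda$ have morphism spaces of the same dimensions to all shifts of simple modules. Comparing minimal complexes gives $M_\gamma\cong\Lambda$.

For a tilting complex $M$ we have $\Hom(M,M[1])=0$, so $\operatorname{End}(M/g)=\operatorname{End}(M)/g$. Hence reduction modulo $g$ preserves minimal approximations and commutes with mutation. By (F1) and (F2), the sequence of mutations given by $\gamma$ takes $e\Pi_0e$ to itself.

The functor $\Pi_0e\Lotimes_{e\Pi_0e}-$ is fully faithful on perfect complexes and sends $e\Pi_0e$ to $P^0_{z_0}$. By Lemma \ref{lem: mutation}, the same sequence of mutations takes $P^0_{z_0}$ to $P_z^0$. Here $z$ is the end of the lift of $\gamma$ or of its complex conjugate, depending on the sign convention in (F2); conjugation reverses the signs of all crossings. Thus $P^0_z\cong P^0_{z_0}$, and Lemma \ref{lem: unframed} gives $z=z_0$. So $\gamma$ is null-homotopic.

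By (F3), $\Stab^\circ_n\sE$ is now the universal cover of a space homotopy equivalent to $Y_J$. It is contractible by Theorem \ref{thm: main}.
\end{proof}

\section{Further remarks}\label{sec: remarks}

\subsection{The unrestricted case}
For $J=\emptyset$, Theorem \ref{thmA} is the theorem of \cite{OA1}, and the argument above gives another proof of it. The heights in \cite{OA2} involve every degree, and the argument there needs an obstruction to layers with null dimension vector. Here Proposition \ref{prop: ties} deals with all ties at once, and connectedness of $\cD$ rules out extra local minima.

\subsection{The role of the fusion category}
For labels in $\{2,3,\infty\}$, and in particular for flops, the unfolding is trivial. For other labels it cannot be replaced by a formal comparison with a larger arrangement, since passing to a linear section need not preserve asphericity. What the fusion ring supplies is a system of positive weights. These turn the integer rank inequalities in the proof of Lemma \ref{lem: support} into inequalities for the real matrix $B$.

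\subsection{Other simplicial arrangements}
One can ask whether every locally finite simplicial arrangement in an open convex cone has aspherical complement. We do not settle this. Our proof depends on having modules whose submodules define the functions $\mu_z$, and we know of no substitute for them in that generality.

\end{document}
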